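\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\def\M{\widetilde M}
\def\pp{\partial}
\def\l{\lambda}
\def\g{\gamma}
\def\s{\sigma}
\def\e{\epsilon}
\def\R{\mathbb R}
\def\J{\mathcal J}
\def\Gb{\overline G}
\def\Mb{\mathcal M^{\rm b}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}

\title[The optimal regularity of the linear drift]{The optimal regularity of the linear drift and the analyticity of the entropy in negatively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $k\geq2$, the linear drift of the Brownian motion on the universal cover of a closed manifold is a $C^k$ function on the space of $C^k$ metrics of negative curvature. This is optimal: whenever that space is not empty, it contains a line segment along which the $k$-th derivative is not H\"older continuous. The stochastic entropy, in contrast, is real analytic. This holds for the $L^\infty$ topology and with no curvature assumption, as soon as the fundamental group is nonelementary hyperbolic.
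\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

A closed negatively curved manifold comes with several rates of growth, some attached to its geodesic flow and some to its Brownian motion. Locally symmetric spaces are known or conjectured to be extremal for them. To study such extremal problems by variational methods, one needs to know how many times these rates can be differentiated with respect to the metric. For the entropies of the geodesic flow this was the subject of \cite{KKPW,KKW,Con}. Here we answer the question for the Brownian motion.

Let $M=\M/\Gamma$ be a closed connected smooth manifold of dimension $m\geq2$, with universal cover $\M$. Given a metric $g$ on $M$, let $p(t,x,y)$ be the heat kernel of its Laplacian on $\M$. The \emph{linear drift} \cite{Gu} and the \emph{stochastic entropy} \cite{K1} are
\[
\ell(g)=\lim_{t\to\infty}\frac1t\int d_g(x,y)\,p(t,x,y)\,d\!\Vol_g(y),\qquad
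h(g)=\lim_{t\to\infty}-\frac1t\int (p\ln p)(t,x,y)\,d\!\Vol_g(y).
\]
Write $\mathcal M^k(M)$ for the set of $C^k$ metrics and, for $k\geq2$, $\Re^k(M)$ for the subset of those with negative sectional curvature. Both are open in the Banach space of $C^k$ symmetric tensors. Write $\Mb(M)$ for the set of bounded measurable metrics with bounded inverse, which is open in $L^\infty$.

After treating conformal changes in \cite{LS1}, Ledrappier and Shu proved in \cite{LS2} that $\ell$ is $C^{k-2}$ along $C^k$ curves in $\Re^k(M)$, $k\geq3$, and that $h$ is $C^1$ along $C^3$ curves in $\Re^3(M)$. They deferred the higher regularity of $h$ to a later paper, which we have not seen. Recently, Butt, Erchenko and Humbert \cite{BEH} gave formulas for the derivative of $\ell$ along conformal deformations of surfaces. Our first result is that no derivative is lost.

\begin{theo}\label{main}
For every integer $k\geq2$, the function $\ell$ is of class $C^k$ on $\Re^k(M)$, in the Fr\'echet sense. In particular, $\l\mapsto\ell(g^\l)$ is $C^k$ for any $C^k$ curve $\l\mapsto g^\l\in\Re^k(M)$. If $M$ is real analytic and $g^\l(x)$ is real analytic in $(\l,x)$, then $\l\mapsto\ell(g^\l)$ is real analytic.
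\end{theo}

For finitely supported random walks on a hyperbolic group, Gou\"ezel \cite{Go2} showed that both the drift and the entropy are analytic functions of the step distribution. One could therefore hope that $\ell$ is analytic on $\Re^k(M)$, or at least smooth along straight lines. This is false, and Theorem \ref{main} cannot be improved by any modulus of continuity.

\begin{theo}\label{sharp}
Assume $\Re^2(M)\neq\emptyset$. There is a nonempty open set $\mathcal O\subset\Re^2(M)$ with the following property. Let $k\geq2$, let $u\in C^\infty(M)$ be nonconstant, and let $\omega>0$ be a nondecreasing function on $(0,\infty)$ with $\omega(0+)=0$. Then, for $g$ in a residual subset of $\mathcal O\cap\Re^k(M)$, the function $f_g(\l)=\ell((1+\l u)g)$ satisfies
\[
\limsup_{\l\to0+}\frac{|f_g^{(k)}(\l)-f_g^{(k)}(0)|}{\omega(\l)}=\infty .
\]
\end{theo}

Taking $\omega(\l)=1/|\ln\l|$ near $0$, we get lines along which $\ell$ is not $C^{k,\alpha}$ for any $\alpha>0$. The theorem concerns one open set. We do not know how many derivatives $\ell$ has near other metrics, for instance near the locally symmetric ones.

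For the entropy, the analogue of Gou\"ezel's theorem does hold, and neither the curvature nor the smoothness of the metric plays a role.

\begin{theo}\label{entropy}
Assume that $\Gamma$ is a nonelementary hyperbolic group. Then $h$ is the restriction to $\mathcal M^2(M)$ of a real analytic function on $\Mb(M)$. In particular, $h$ is real analytic on $\mathcal M^k(M)$ and on $\Re^k(M)$ for every $k\geq2$.
\end{theo}

In negative curvature, $h/\ell$ is, up to a constant, the dimension of the harmonic measure for the visual distance \cite{L}. It was shown to be $C^1$ in \cite{LS2}. Since $h$ and $\ell$ are positive, we obtain the following.

\begin{cor}
For $k\geq2$, the ratio $h/\ell$ is $C^k$ on $\Re^k(M)$. If $\Re^k(M)\neq\emptyset$, it is not of class $C^{k,\alpha}$ for any $\alpha>0$.
\end{cor}

The proof in \cite{LS2} differentiates the heat kernel. We work with the Green function $G$ instead. Fix $o\in\M$. For $x\in\M$ and distinct $\xi,\eta\in\pp\M$, the Martin kernel and the Na\"im kernel \cite{Na} are
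\[
K_\xi(x)=\lim_{y\to\xi}\frac{G(x,y)}{G(o,y)},\qquad
\Theta(\xi,\eta)=\lim_{x\to\xi,\,y\to\eta}\frac{G(x,y)}{G(x,o)G(o,y)} .
\]
Let $\nu$ be the harmonic measure on $\pp\M$ seen from $o$. The \emph{harmonic current} (cf.\ \cite{K2}) is the $\Gamma$-invariant measure
\[
\J=\Vol_g(M)^{-1}\,\Theta\;\nu\otimes\nu
\]
on the set $\pp^2\M$ of pairs of distinct boundary points. A superscript indicates the metric when needed.

\begin{theo}\label{analytic}
Assume that $\Gamma$ is a nonelementary hyperbolic group.
\begin{itemize}
\item[i)] For every $\beta>0$, the map $g\mapsto\nu^g$ is real analytic from $\Mb(M)$ to the dual of the H\"older space $C^\beta(\pp\M)$.
\item[ii)] For every $g_0\in\Mb(M)$ and every ball $B\subset\M$ there is $\beta>0$ such that $g\mapsto(\xi\mapsto\ln K^g_\xi|_B)$ is real analytic near $g_0$, with values in $C^\beta(\pp\M,\,W^{1,2}(B)\cap C(\overline B))$.
\item[iii)] For every $\beta>0$ and every compact $D\subset\pp^2\M$, the map $g\mapsto\J^g$ is real analytic from $\Mb(M)$ to the dual of the space of $C^\beta$ functions supported in $D$.
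\end{itemize}
\end{theo}

Parts i) and ii) replace the $C^{k-2}$ dependence of the harmonic measure in \cite[Theorem 1.2]{LS2} by analytic dependence. The idea of obtaining the Martin kernel from a nonlinear fixed point problem is due to Gou\"ezel \cite{Go2}. In our setting the problem is the Riccati equation satisfied by $\nabla\ln K_\xi$.

For Theorem \ref{main} we write $\ell(g)$ as the $g$-length of $\J^g$. The current is analytic in $g$, and the length of a current has one more derivative than the geodesics, by the first variation formula. Similar arguments for the geodesic flow are in \cite{KKW,Con,ST}. For Theorem \ref{sharp} we smooth a cone point, a device used on surfaces in \cite{EK}. This forces the invariant measure defined by $\J^g$ to project to a set of dimension less than two in $M$. Such a measure sees the top derivative of the metric with no help from averaging.

Section 2 collects the potential theory we need. Taking Theorem \ref{analytic} for granted, we prove Theorem \ref{main} in Section 3 and Theorem \ref{sharp} in Section 4. Theorem \ref{analytic} is proved in Section 5, which relies on Section 2 only, and Theorem \ref{entropy} is deduced in Section 6.

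\section{Preliminaries}

From now on $\Gamma$ is nonelementary hyperbolic. This is the case if $\Re^2(M)\neq\emptyset$.

\subsection{Notation}
Fix a smooth metric $g_*$. Unless another metric is indicated, distances, balls, Gromov products $(x|y)_z$, $\nabla$, $\Div$ and the volume $dx$ are those of $g_*$, and $(x|y)=(x|y)_o$. We use freely the approximation by trees and the stability of quasi-geodesics \cite[III.H]{BH}; ``near'' means within a bounded distance. A function on $\pp\M$ is $C^\beta$ if $|f(\xi)-f(\eta)|\leq Ce^{-\beta(\xi|\eta)}$. Positive constants $C,c,\e$ may change from line to line. In this section they depend on $g\in\Mb(M)$ only through its bi-Lipschitz constant with respect to $g_*$.

Choose $R\geq1$ and a smooth $\chi\geq0$, supported in $B(o,R)$, whose translates $\chi_\g=\chi\circ\g^{-1}$, $\g\in\Gamma$, add up to $1$. Put $B_\g=B(\g o,R)$. Let $\Xi$ be an invariant signed measure on a $\Gamma$-space, and let $\chi',\chi''\geq0$ be two functions whose translates add up to $1$. Inserting $\sum_\g\chi''\circ\g$ and changing variables gives
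\begin{equation}\label{unfold}
\int\chi'\,d\Xi=\int\chi''\,d\Xi\qquad\text{provided }\int\chi'\,d|\Xi|<\infty .
\end{equation}

\subsection{The Green function}
For $g\in\Mb(M)$, let $A=\sqrt{\det g}\;g^{-1}$, computed in $g_*$-orthonormal frames. Both $A$ and $\Vol_g(M)$ are analytic functions of $g$. The harmonic functions of $g$ are the weak solutions of $Lw:=\Div(A\nabla w)=0$. They obey the maximum principle and the Harnack inequality. Since $\Gamma$ is not amenable, $\int|\nabla w|^2\geq c\int w^2$ on $W^{1,2}(\M)$ by \cite{Br}. Hence $L$ has a symmetric Green function $G$, which is comparable to $1$ when $d(x,y)=1$. Put $\Gb=\min(G,1)$. Moving $x$ or $y$ by a bounded amount changes $\Gb(x,y)$ by a bounded factor.

Fix $\kappa>0$ smaller than the De Giorgi--Nash exponent of $L$. For a vector field $F$, a function $f$ and a ball $B$, define the Morrey norms
\[
[f]_B=\sup_{x\in B,\;r\leq1}r^{2-m-2\kappa}\int_{B\cap B(x,r)}|f|,\qquad\|F\|_B=[\,|F|^2\,]_B^{1/2}.
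\]
Let $B'$ be concentric with $B$, of radius larger by $1$. Morrey's lemma gives $\osc_Bw\leq C\|\nabla w\|_{B'}$. If $Lw=\Div F+f$ in $B'$, then
\begin{equation}\label{local}
\sup_B|w|+\|\nabla w\|_B\leq C_B\big(\|w\|_{L^2(B')}+\|F\|_{B'}+[f]_{B'}\big),
\end{equation}
where $C_B$ depends on $B$ only through its radius. This standard estimate follows from De Giorgi's theorem by Campanato's iteration (see \cite[Chapter 4]{HL}). The term $f$ is handled like $\Div F$, because its norm in $W^{-1,2}(B(x,r))$ is at most $C[f]_{B'}r^{(m-2+2\kappa)/2}$, as one sees by summing the Green energy of $|f|$ over dyadic annuli. Morrey norms are used to perturb measurable coefficients in \cite{Au}.

\begin{lem}\label{green}
{\rm i)} Let $\Omega\subset\M$ be open, with Dirichlet Green function $G_\Omega$ and length distance $d_\Omega$. If $B(x,1)$ and $B(y,1)$ are disjoint and contained in $\Omega$, then $G_\Omega(x,y)\leq Ce^{-c\,d_\Omega(x,y)}$. In particular $\Gb\leq Ce^{-cd}$.

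{\rm ii)} The matrix $\Gb(\g o,\g'o)$ is bounded on $l^p(\Gamma)$ for $1<p<\infty$. In particular its rows are in $l^p(\Gamma)$.

{\rm iii)} If $F$ and $f$ vanish outside $B_\g$, the solution $w\in W^{1,2}(\M)$ of $Lw=\Div F+f$ satisfies, for all $\g'$,
\[
\sup_{B_{\g'}}|w|+\|\nabla w\|_{B_{\g'}}\leq C\big(\|F\|_{B_\g}+[f]_{B_\g}\big)\,\Gb(\g o,\g'o).
\]
\end{lem}

\begin{proof}
i) Let $w\in W_0^{1,2}(\Omega)$ solve $Lw=-1_{B(y,1/2)}$, and put $\phi=\min(d_\Omega(y,\cdot),n)$. Test the equation against $e^{2c\phi}w$. For small $c$ the spectral gap gives $\|e^{c\phi}w\|_{L^2}\leq C$ uniformly in $n$, and the Harnack inequality concludes.

ii) The semigroup $e^{tL}$ is a contraction on $L^1$ and $L^\infty$ and decays exponentially on $L^2$. By interpolation, $G=\int_0^\infty e^{tL}dt$ is bounded on $L^p$. Apply it to nonnegative combinations of the $1_{B_\g}$.

iii) Normalize the norm of the data to be $1$. Then $\|w\|_{W^{1,2}}\leq C$, so by \eqref{local} $w$ is bounded by $C$ and tends to $0$ at infinity. The maximum principle gives $|w|\leq C\Gb(\cdot,\g o)$. Now use \eqref{local} again.
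\end{proof}

\subsection{Ancona's inequalities}
The next two lemmas go back to Ancona \cite{An1,An2} and to Anderson and Schoen \cite{AS}. We need uniform constants for measurable coefficients, so we give proofs. The first one follows \cite{GL,Go1}.

\begin{lem}\label{ancona}
For all $x,y,z$ we have $\Gb(x,z)\geq c\,\Gb(x,y)\Gb(y,z)$. If $y$ is within distance $r$ of a geodesic $[x,z]$, then $\Gb(x,z)\leq C_r\Gb(x,y)\Gb(y,z)$.
\end{lem}

\begin{proof}
The lower bound follows from the Harnack inequality and the maximum principle. For the upper bound we may assume that $y=\s(0)$, where $\s$ is a geodesic from $x$ to $z$, and that $x,z$ are at distance at least $10$ from $y$. For $s,t\geq10$, let $C(s,t)$ be the supremum of
\[
\frac{G(x',z')}{G(x',y)G(y,z')},\qquad x'\in\overline B(\s(-s),s/10),\quad z'\in\overline B(\s(t),t/10).
\]
Suppose that $s\geq t$ and $s$ is large, and let $\Omega$ be the complement of $\overline B(\s(-s/2),s/20)$. The segment $[x',z']$ passes near $\s(-s/2)$, so $d_\Omega(x',z')\geq e^{cs}$ by \cite[III.H.1.6]{BH}. Also $G(x',z')\geq e^{-Cs}$ by the Harnack inequality. Thus Lemma \ref{green} i) gives $G_\Omega(x',z')\leq s^{-1}G(x',z')$. By the maximum principle,
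\[
G(\cdot,z')-G_\Omega(\cdot,z')\leq C(s/2,t)\,G(\cdot,y)\,G(y,z')\quad\text{in }\Omega .
\]
Hence $C(s,t)\leq(1-1/s)^{-1}C(s/2,t)$, and symmetrically if $t\geq s$. Iterate until $s$ and $t$ are bounded. The product of the factors stays bounded.
\end{proof}

\begin{lem}\label{osc}
Let $x,y,y'\in\M$, $T=(y|y')_x$, $v=G(\cdot,y')$ and $U_t=\{p:(p|y)_x<t\}$. Suppose that, outside $B(y,R+1)$, the real function $w$ is harmonic and $|w|\leq\Gb(\cdot,y)$. Then, for $0<t\leq T-C$,
\[
\osc_{U_t}(w/v)\leq Ce^{-\e(T-t)}\,\Gb(x,y)/v(x).
\]
\end{lem}

\begin{proof}
Let $\s$ be a geodesic from $x=\s(0)$ to $y$. For $p\in U_t$, both $[p,y]$ and $[p,y']$ pass near $\s(t)$. By Lemma \ref{ancona}, $|w/v|\leq C\Gb(x,y)/v(x)$ on $U_t$. So it suffices to find $r,c>0$ such that $O(t)=\osc_{U_t}(w/v)$ satisfies $O(t-2r)\leq(1-c)O(t)$.

Put $z=\s(t-r)$, so that $B(z,r)\subset U_t$, and let $p\in U_{t-2r}$. If $q\notin U_t$, then $[p,q]$ passes near $z$. Hence $G(p,q)\leq Ce^{-cr}G(p,z)\leq\frac12G(p,z)$, once $r$ is fixed large enough. By the maximum principle, $G_{U_t}(p,z)\geq\frac12G(p,z)$.

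The functions $w-(\inf_{U_t}w/v)v$ and $(\sup_{U_t}w/v)v-w$ are harmonic and nonnegative on $U_t$, with sum $O(t)v$. One of them, say $H$, has $H(z)\geq O(t)v(z)/2$. The Harnack inequality, the maximum principle and Lemma \ref{ancona} give
\[
H(p)\geq cH(z)\,G_{U_t}(p,z)\geq c\,O(t)\,v(z)\,G(p,z)\geq c\,O(t)\,v(p).
\]
This is the required decay.
\end{proof}

\subsection{The harmonic measure and the harmonic current}\label{sec-current}
Apply Lemma \ref{osc} with $x=o$ and $w=cG(\cdot,y)$. When $(y|y')-(p|y)$ is large, we get
\begin{equation}\label{strong}
\left|\frac{G(p,y)\,G(o,y')}{G(o,y)\,G(p,y')}-1\right|\leq Ce^{-\e((y|y')-(p|y))}.
\end{equation}
So $K_\xi$ and $\Theta$ are well defined. The kernel $K_\xi$ is H\"older in $\xi$, locally uniformly on $\M$, and $\Theta$ is locally H\"older on $\pp^2\M$. Lemma \ref{osc} remains true for $y'=\xi$ and $v=K_\xi$. By Lemma \ref{ancona}, $\Theta\geq c$, $\Theta$ is bounded on compact sets, and
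\begin{equation}\label{Kbound}
K_\xi(x)\asymp\Gb(x,p)\,K_\xi(p)\qquad\text{if $p$ is near the ray }[x,\xi).
\end{equation}
In particular, $K_\xi$ is unbounded along $[o,\xi)$, and $K_\xi(x)\asymp\Gb(x,o)$ when $(x|\xi)$ is bounded.

By Martin's representation theorem (see \cite{An2}), each positive harmonic function is an integral of the $K_\xi$ against a measure on $\pp\M$. Let $\nu$ represent the constant $1$. By \eqref{Kbound}, $\int fK_\xi\,d\nu(\xi)$ is the harmonic function with boundary values $f$, for every continuous $f$. Thus $\nu$ is the harmonic measure, and the family $\nu_x=K_\xi(x)\nu$ is $\Gamma$-equivariant. The measure $\J$ does not depend on $o$, so it is $\Gamma$-invariant. Since $K_\xi$ is unbounded, $\nu$ has no atoms. Finitely many translates of any open set cover $\pp\M$, so compactness and the Harnack inequality give, for all $\xi$,
\begin{equation}\label{support}
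\nu\{\eta:(\xi|\eta)\geq r\}\geq c_r>0 .
\end{equation}

The Na\"im kernel is a flux. Put $W_{\xi\eta}=A(K_\eta\nabla K_\xi-K_\xi\nabla K_\eta)$. If $F$ is a bounded Lipschitz function which is constant on neighborhoods of $\xi$ and of $\eta$ in $\M\cup\pp\M$, then
\begin{equation}\label{flux}
\int\langle W_{\xi\eta},\nabla F\rangle\,dx=\big(F(\xi)-F(\eta)\big)\,\Theta(\xi,\eta).
\end{equation}
Indeed, with $G_x=G(\cdot,x)$, the field $A(G_y\nabla G_x-G_x\nabla G_y)$ is integrable and has divergence $G(x,y)(\delta_y-\delta_x)$. Pair it with $\nabla F$, divide by $G(x,o)G(o,y)$, and let $x\to\xi$, $y\to\eta$. The contribution of $B_\g$ is at most $C_F\Gb(o,\g o)^2$, which is summable.

Let $d\mathbf m=\Vol_g(M)^{-1}\chi(x)\,d\nu_x(\xi)\,d\!\Vol_g(x)$. We use Kaimanovich's formulas \cite{K1}:
\begin{equation}\label{kaim}
h(g)=\int|\nabla^g\ln K_\xi|_g^2\,d\mathbf m\quad(g\in\mathcal M^2(M)),\qquad
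\ell(g)=\int\Delta_gb_\xi\,d\mathbf m\quad(g\in\Re^2(M)).
\end{equation}
Here $b_\xi(x)=\lim_{y\to\xi}(d_g(x,y)-d_g(o,y))$ is the Busemann function. They are usually stated for smoother metrics (see also \cite[Sections 2.4 and 7]{LS2}). Their proofs need only $C^2$ metrics, for which It\^o's formula applies and $b_\xi$ is $C^2$.

\subsection{Holomorphic families of H\"older functions}

\begin{lem}\label{two}
Let $\Phi(Z,y)$ be a bounded Banach-valued function, where $Z$ ranges over a ball about $0$ in the complexification of a real Banach space. Assume that $\Phi$ is holomorphic in $Z$ for each $y$, and $\alpha$-H\"older in $y$, uniformly for real $Z$. Then $Z\mapsto\Phi(Z,\cdot)$ is holomorphic near $0$ with values in $C^{\alpha/2}$.
\end{lem}

\begin{proof}
Write $Z=Z_1+iZ_2$ and consider $\Phi(Z_1+\zeta Z_2,y)-\Phi(Z_1+\zeta Z_2,y')$ on the half disc $|\zeta|<3$, $\operatorname{Im}\zeta>0$. The diameter has harmonic measure at least $1/2$ seen from $i$. By the two constants theorem, $\Phi(Z,\cdot)$ is bounded in $C^{\alpha/2}$ for small $Z$. Cauchy's formula then gives holomorphy in that space.
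\end{proof}

\section{Regularity of the linear drift}

Let $\s,\s'$ be geodesics of a negatively curved metric on $\M$. The distance $f(t)$ from $\s(t)$ to the line $\s'$ is convex. If the curvature is at most $-a^2$ along the segment that realizes this distance, Hessian comparison gives
\begin{equation}\label{compare}
(\sinh af)''\geq a^2\sinh af .
\end{equation}
So geodesics that are at bounded distance for $|t|\leq T$ are $Ce^{-aT}$-close for bounded $t$. In particular, a geodesic depends H\"older continuously on its endpoints.

\subsection{The drift as a length}
Let $\s_{\eta\xi}$ be the unit speed $g$-geodesic from $\eta$ to $\xi$.

\begin{prop}\label{length}
For $g\in\Re^2(M)$ we have $\displaystyle\ell(g)=\int_{\pp^2\M}\int_\R\chi(\s_{\eta\xi}(t))\,dt\,d\J^g(\xi,\eta)$.
\end{prop}

\begin{proof}
Integrate by parts in \eqref{kaim}. The term containing $\nabla\chi$ vanishes, because the field $\int\nabla b_\xi\,d\nu_x(\xi)$ is $\Gamma$-invariant and $\sum\nabla\chi_\g=0$. Since $\int K_\eta\,d\nu(\eta)=1$, we have $A\nabla K_\xi=\int W_{\xi\eta}\,d\nu(\eta)$. Put $\tau_{\xi\eta}=(b_\eta-b_\xi)/2$. As $W_{\eta\xi}=-W_{\xi\eta}$, we obtain
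\[
\Vol_g(M)\,\ell(g)=-\iiint\chi\langle W_{\xi\eta},\nabla b_\xi\rangle\,dx\,d\nu\,d\nu=\iiint\chi\langle W_{\xi\eta},\nabla\tau_{\xi\eta}\rangle\,dx\,d\nu\,d\nu .
\]
Parametrize $\s_{\eta\xi}$ so that $\tau_{\xi\eta}(\s_{\eta\xi}(t))=t$. The measure $\langle W_{\xi\eta},\nabla\tau_{\xi\eta}\rangle\,dx\,d\nu\,d\nu$ is $\Gamma$-invariant. By \eqref{unfold} we may replace $\chi(x)$ by $\chi(\s_{\eta\xi}(\tau_{\xi\eta}(x)))$. The inner integral becomes $\int\langle W_{\xi\eta},\nabla F\rangle dx$, where
\[
F(x)=\int_{-\infty}^{\tau_{\xi\eta}(x)}\chi(\s_{\eta\xi}(t))\,dt .
\]
Now $\tau_{\xi\eta}(x)$ is the difference of the $g$-Gromov products of $x$ with $\xi$ and with $\eta$. It tends to $+\infty$ at $\xi$ and to $-\infty$ at $\eta$. So $F$ is constant near both points, and \eqref{flux} concludes.
\end{proof}

\subsection{Regularity of the Morse correspondence}
Fix $g_0\in\Re^k(M)$, with unit tangent bundle $\pi:SM\to M$ and geodesic flow $\Phi_t$. A dot denotes the derivative along $\Phi_t$. Embed $M$ smoothly in a Euclidean space. The following is a variant of the structural stability theorem of \cite{LMM,KKPW}. We include a proof because we need the case $k=2$ and the estimate in ii).

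\begin{lem}\label{morse}
There are a neighborhood $\mathcal V$ of $g_0$ in $\Re^k(M)$, a number $\alpha>0$, and maps $\Psi_g:SM\to M$ for $g\in\mathcal V$, close to $\Psi_{g_0}=\pi$, such that:
\begin{itemize}
\item[i)] each curve $t\mapsto\Psi_g(\Phi_tv)$ is a $g$-geodesic, parametrized with positive speed;
\item[ii)] $g\mapsto(\Psi_g,\dot\Psi_g)$ is $C^{k-1}$ with values in $C^0(SM)$, and is Lipschitz for the $C^1$ norm of $g$;
\item[iii)] $\Psi_g$ and $\dot\Psi_g$ are bounded in $C^\alpha(SM)$, uniformly in $g$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Pi$ be the nearest point projection onto $M$, and let $E_v$ be the Euclidean orthogonal complement of $v$ in $T_{\pi v}M$. Let $\mathcal Y^j$ be the Banach space of continuous sections $Y$ of $E$ with $j$ continuous derivatives along the flow. For small $Y\in\mathcal Y^2$, put $\Psi=\Pi(\pi+Y)$. Take the $g$-acceleration of $t\mapsto\Psi(\Phi_tv)$ at $t=0$, remove its Euclidean component along the velocity, and project the result orthogonally to $E_v$. This defines $\mathcal E(g,Y)\in\mathcal Y^0$, which vanishes exactly when i) holds.

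The quantity $\mathcal E(g,Y)(v)$ is a smooth function of $Y,\dot Y,\ddot Y$ and of the $1$-jet of $g$ at $\Psi(v)$, with coefficients continuous in $v$. Hence $\mathcal E$ is $C^{k-1}$, and $\|D_g\mathcal E\cdot S\|\leq C\|S\|_{C^1}$. Identify $E_v$ with the $g_0$-orthogonal complement of $v$ by projecting along $v$. Then $D_Y\mathcal E(g_0,0)$ is the Jacobi operator $Y\mapsto Y''+R_{g_0}(Y,v)v$. Since the curvature is negative, the maximum principle shows that along each geodesic, a bounded right-hand side has a unique bounded solution, with a uniform bound. By uniqueness and compactness, this solution is continuous in $v$. So $D_Y\mathcal E(g_0,0)$ is an isomorphism, and the implicit function theorem gives i) and ii).

If $v,w$ are at a small distance $r$, their orbits stay close for $|t|\leq c|\ln r|$. The corresponding $g$-geodesics are then at bounded distance for those times, so they are $Cr^c$-close near $t=0$ by \eqref{compare}. The point $\Psi_g(v)$ is where the first one crosses the hypersurface $\Pi(\pi v+E_v)$. This crossing is uniformly transversal, and the hypersurface is Lipschitz in $v$. Hence $\Psi_g$ is uniformly H\"older. Finally $\dot\Psi_g=t^{-1}(\Psi_g\circ\Phi_t-\Psi_g)+O(t)$, and optimizing in $t$ gives iii) for a smaller $\alpha$.
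\end{proof}

\subsection{Differentials of the linear drift}\label{sec-diff}
For $g_1\in\Mb(M)$, the current $\J^{g_1}$ defines a finite $\Phi_t$-invariant measure $\mu_{g_1}$ on $SM$ by
\[
\mu_{g_1}(\phi)=\int_{\pp^2\M}\int_\R\chi(\s_{\eta\xi}(t))\,\phi(\dot\s_{\eta\xi}(t))\,dt\,d\J^{g_1}(\xi,\eta),
\]
where the geodesics are now those of $g_0$. If $\phi$ is H\"older, the inner integral is a H\"older function supported in a fixed compact set. By Theorem \ref{analytic} iii),
\begin{equation}\label{mu}
g_1\mapsto\mu_{g_1}\in C^\beta(SM)^*\ \text{ is real analytic on }\Mb(M),\text{ for every }\beta>0 .
\end{equation}
In particular the mass of $\mu_{g_1}$ is locally bounded, and $g_1\mapsto\mu_{g_1}(\phi)$ is continuous, uniformly for $\phi$ in a compact subset of $C^0(SM)$. For $g\in\mathcal V$, put
\[
\Lambda(g_1,g)=\mu_{g_1}\big(|\dot\Psi_g|_g\big).
\]
By \eqref{unfold}, we may evaluate $\chi$ at the lift of $\Psi_g(\dot\s_{\eta\xi}(t))$ instead of $\s_{\eta\xi}(t)$. Proposition \ref{length} then reads
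\begin{equation}\label{diag}
\ell(g)=\Lambda(g,g).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We show that $\Lambda$ is $C^k$ on $\Mb(M)\times\mathcal V$.

Let $g,g'\in\mathcal V$. The lifts of $\Psi_g(\Phi_tv)$ and $\Psi_{g'}(\Phi_tv)$ stay at bounded distance, and the first minimizes $g$-length. Averaging over $t\in[0,T]$ and letting $T\to\infty$ gives $\mu_{g_1}(|\dot\Psi_g|_g)\leq\mu_{g_1}(|\dot\Psi_{g'}|_g)$. The same holds with $g$ and $g'$ exchanged. Therefore
\[
\mu_{g_1}\big(|\dot\Psi_{g'}|_{g'}-|\dot\Psi_{g'}|_g\big)\leq\Lambda(g_1,g')-\Lambda(g_1,g)\leq\mu_{g_1}\big(|\dot\Psi_g|_{g'}-|\dot\Psi_g|_g\big).
\]
So $\Lambda$ is differentiable in its second variable, with
\begin{equation}\label{first}
D_2\Lambda(g_1,g)S=\mu_{g_1}\big(e(g)S\big),\qquad e(g)S=\frac{S_{\Psi_g}(\dot\Psi_g,\dot\Psi_g)}{2|\dot\Psi_g|_g}.
\end{equation}
The derivatives of order $k-1$ of the tensors $S$ in the unit ball of $C^k$ are uniformly Lipschitz. By Lemma \ref{morse}, $e$ is thus a $C^{k-1}$ map from $\mathcal V$ to the space of bounded operators $C^k\to C^0(SM)$, and it is bounded with values in the operators $C^k\to C^\alpha(SM)$. Put $e_j=D^je$ for $0\leq j\leq k-1$, and shrink $\mathcal V$ so that these maps are bounded. Then
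\[
D_2^{j+1}\Lambda(g_1,g)=\mu_{g_1}\circ e_j(g).
\]

Evaluate $e_j(g)$ on vectors of norm at most $1$, and compare it with the $j$-fold difference quotient of $e$ with step $t$. That quotient has $C^\alpha$ norm at most $Ct^{-j}$.

If $j\leq k-2$, the error is at most $Ct$ in $C^0$. Optimizing in $t$, we see that $e_j$ is bounded with values in $C^{\alpha/k}$ (on a smaller $\mathcal V$). Being continuous with values in $C^0$, it is continuous with values in $C^\beta$ for $\beta=\alpha/(2k)$. The same is true of $g\mapsto|\dot\Psi_g|_g$. By \eqref{mu}, all partial derivatives $D_1^iD_2^j\Lambda$ with $j\leq k-1$ exist and are jointly continuous.

If $j=k-1$ and $g$ is fixed, the error tends to $0$ with $t$, uniformly in the vectors. So $e_{k-1}(g)$ sends bounded sets to relatively compact subsets of $C^0(SM)$. Write
\[
D_2^k\Lambda(g_1',g')-D_2^k\Lambda(g_1,g)=\mu_{g_1'}\circ\big(e_{k-1}(g')-e_{k-1}(g)\big)+(\mu_{g_1'}-\mu_{g_1})\circ e_{k-1}(g).
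\]
Both terms tend to $0$ in norm as $(g_1',g')\to(g_1,g)$. Thus all partial derivatives of order at most $k$ are continuous, and $\Lambda$ is $C^k$. By \eqref{diag}, so is $\ell$.

In the analytic case, take $g_0=g^{\l_0}$ and a real analytic embedding of $M$. Then $\mathcal E(g^\l,Y)$ is analytic in $(\l,Y)$, so $\l\mapsto|\dot\Psi_{g^\l}|_{g^\l}$ is analytic near $\l_0$ with values in $C^0(SM)$. By Lemma \ref{morse} iii) and Lemma \ref{two}, it is analytic with values in $C^{\alpha/2}(SM)$. Now use \eqref{mu} and \eqref{diag}.
\end{proof}

\section{Optimality of the regularity}

\subsection{A smoothed cone point}
Assume $\Re^2(M)\neq\emptyset$. We first choose $g_*$ smooth, negatively curved, and hyperbolic on a small ball $B(o,r_0)$. This is a case of the local flexibility of \cite{BHa}, and can be seen directly. In normal coordinates, a smooth negatively curved metric $g$ and the hyperbolic metric $g_H$ differ by $O(r^2)$, where $r$ is the distance to the origin. Let $\zeta(r)\in[0,1]$ be a logarithmic cutoff, equal to $1$ near $0$, with small support and with $|r\zeta'|+|r^2\zeta''|$ small. The curvature tensor of $g+\zeta(g_H-g)$ is close to a convex combination of those of $g$ and $g_H$ at the origin. So this metric is negatively curved.

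\begin{lem}\label{cone}
There are $a,c,r_1>0$ and, for all small $\delta>0$, smooth metrics $g_\delta$, uniformly bi-Lipschitz to $g_*$ and of curvature at most $-a^2$, such that:
\begin{itemize}
\item[i)] the curvature is at most $-c\delta^{-2}$ on $B(o,5\delta)$;
\item[ii)] for some points $\xi_\delta^\pm\in\pp\M$, the sets $U^\pm=\{\xi:(\xi|\xi^\pm_\delta)\geq r_1\}$ are disjoint, and each $g_\delta$-geodesic from $U^-$ to $U^+$ meets $\overline B(o,\delta)$.
\end{itemize}
\end{lem}

\begin{proof}
Fix a cutoff $\zeta$ which equals $1$ on $[0,r_0/2]$ and $0$ near $r_0$. In polar coordinates on $B(o,r_0)$, replace $g_*$ by $dr^2+\varrho(r)^2d\theta^2$, where
\[
\varrho(r)=\sinh r+\e\,\zeta(r)\big(r-\delta\arctan(r/\delta)\big).
\]
Do the same on all translates of the ball. Fix $\e>0$ so small that $\varrho''\geq\frac12\sinh r$ on $[r_0/2,r_0]$ for all small $\delta$. On $[0,r_0/2]$ we have $\varrho''=\sinh r+2\e r\delta^2/(\delta^2+r^2)^2$. Also $1\leq\varrho/\sinh r\leq1+\e$.

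The sectional curvatures lie between $-\varrho''/\varrho$ and $(1-\varrho'^2)/\varrho^2$. If $\varrho''\geq b^2\varrho$ on $[0,r]$, then $\varrho'^2-1\geq b^2\varrho^2$ there, by integration. This gives the uniform curvature bound and i).

We have $\varrho'\geq1+\e/2$ on $[\delta,r_0/2]$. Consider a geodesic in $B(o,r_0/2)$ whose least distance to $o$ is $r_2\geq\delta$. By Clairaut's relation, the angle it sweeps is at most
\[
2\int_{r_2}^{r_0/2}\frac{\varrho(r_2)\,dr}{\varrho\sqrt{\varrho^2-\varrho(r_2)^2}}\leq\frac{\pi}{1+\e/2}.
\]
Let $\xi_\delta^\pm$ be the ends of a $g_\delta$-geodesic $\s$ with $\s(0)=o$. By \eqref{compare}, a geodesic from $U^-$ to $U^+$ passes within $Ce^{-cr_1}$ of $\s(\pm r_0/4)$, uniformly in $\delta$. For large $r_1$ it sweeps an angle greater than $\pi/(1+\e/2)$, and ii) follows.
\end{proof}

\subsection{A projection of small dimension}

\begin{prop}\label{dimension}
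There is a nonempty open set $\mathcal O\subset\Re^2(M)$ such that, for each smooth $g_0\in\mathcal O$, the following holds for the measure $\mu=\mu_{g_0}$ on the unit tangent bundle of $g_0$. Almost every vector lies in one of countably many Borel sets $\mathcal Z_n$ whose projections $\pi\mathcal Z_n$ have upper box dimension at most $3/2$.
\end{prop}

\begin{proof}
Let $\mathcal O$ be a small $C^2$ neighborhood of $g_\delta$, with $\delta$ to be chosen. Distances in this proof are those of $g_0\in\mathcal O$, and constants do not depend on $\delta$ unless indicated. If $\mathcal O$ is small, the curvature of $g_0$ is at most $-a^2/2$ everywhere and at most $-c\delta^{-2}$ on $B(o,4\delta)$. By Lemma \ref{morse}, we may also assume that all geodesics from $U^-$ to $U^+$ meet $B(o,2\delta)$.

Let $\mathcal W$ be the set of $v$ whose geodesic meets the image of $B(o,2\delta)$ in $M$ at some time in $[0,1]$. The estimates of Section \ref{sec-current} are uniform in $\delta$. They give $\mu(SM)\leq C$ and, by \eqref{support},
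\[
\mu(\mathcal W)\geq c\,\J(U^+\times U^-)\geq c .
\]
Since $\J$ is equivalent to a product measure, $\mu$ is ergodic by Hopf's argument. So there is $c_1>0$, independent of $\delta$, such that the following sets cover almost all of $SM$. Let $\mathcal Z_n$ consist of the $v$ whose orbit spends in $\mathcal W$ a proportion at least $c_1$ of each of the intervals $[0,T]$ and $[-T,0]$, for all $T\geq n$.

Let $\s$ be a lift of the geodesic of $v$, and let $f(t)$ be the distance from $\s(t)$ to another geodesic. We claim that if $\Phi_tv\in\mathcal W$, and $f$ is nondecreasing and at most $\delta$ on $[t,t+3]$, then
\begin{equation}\label{gain}
f(t)\leq C\delta f(t+3).
\end{equation}
Indeed, $\s$ stays in a translate of $B(o,3\delta)$ during an interval $[t_0,t_0+\delta]$, with $t_0\in[t,t+1]$. Put $y=b^{-1}\sinh bf$ with $b=c/\delta$. On $[t,t+3]$, the function $y$ is convex, nondecreasing and comparable to $f$. By \eqref{compare}, $y''\geq b^2y$ on $[t_0,t_0+\delta]$. Hence $y(t+3)\geq y'(t_0+\delta)\geq b^2\delta\,y(t)$, which is \eqref{gain}. There is a symmetric statement when $f$ is nonincreasing.

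Now let $v\in\mathcal Z_n$, lifted so that $\s(0)$ is in a fixed compact fundamental domain, and let $T\geq n$. The possible points $\s(\pm T)$ are covered by $Ce^{HT}$ unit balls, with $H$ independent of $\delta$. Let $f$ be the distance to the geodesic through the centers of two such balls that contain $\s(-T)$ and $\s(T)$. By \eqref{compare}, $f\leq\delta$ on $[-T+T_\delta,T-T_\delta]$ for some $T_\delta$. By convexity, $f$ is nondecreasing on $[0,T]$ or nonincreasing on $[-T,0]$. In either case we can apply \eqref{gain} or its symmetric form on at least $c_1T/3-C_\delta$ disjoint intervals. Thus
\[
f(0)\leq C_\delta(C\delta)^{c_1T/3}\leq C_\delta e^{-4HT},
\]
provided $\delta$ is small enough. So $\pi\mathcal Z_n$ lies within $\rho=C_\delta e^{-4HT}$ of $Ce^{2HT}$ geodesic segments of bounded length. It is therefore covered by $C_\delta\rho^{-3/2}$ balls of radius $2\rho$.
\end{proof}

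\subsection{Proof of Theorem \ref{sharp}}
Let $\mathcal F_n$ be the set of $g\in\mathcal O\cap\Re^k(M)$ such that $|f_g^{(k)}(\l)-f_g^{(k)}(0)|\leq n\omega(\l)$ whenever $0<\l\leq1/n$ and $(1+\l u)g\in\Re^k(M)$. By Theorem \ref{main}, it is closed in $\mathcal O\cap\Re^k(M)$. It suffices to show that it has empty interior. Suppose instead that it contains a $C^k$ neighborhood of some $g_0$, which we may take smooth. Put
\[
\mathsf D_\l f=\sum_{i=0}^{k+1}(-1)^i\binom{k+1}{i}f(i\l).
\]
This operator kills polynomials of degree $k$. So, for $g$ near $g_0$ and $\l$ small,
\begin{equation}\label{absurd}
|\mathsf D_\l f_g|\leq Cn\,\l^k\,\omega((k+1)\l).
\end{equation}
We shall contradict this. Put $g^\l=(1+\l u)g_0$, $\Psi_\l=\Psi_{g^\l}$ and $\mu=\mu_{g_0}$.

\smallskip\noindent\emph{Step 1. The displacement of the geodesics.}
Let $V=\pp_\l\Psi_\l|_{\l=0}$, a continuous section of the bundle $E$ of Lemma \ref{morse}. Linearizing the geodesic equation, we find that its $g_0$-normal part solves
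\[
V''+R_{g_0}(V,v)v=\tfrac12(\nabla^{g_0}u)^\perp .
\]
Since $u$ is not constant, $V$ is not identically zero. By \eqref{support}, $\mu$ has full support. By Proposition \ref{dimension}, there are $\tau>0$ and a Borel set $\mathcal Z\subset\{|V|\geq2\tau\}$ with $\vartheta:=\mu(\mathcal Z)>0$, such that $\pi\mathcal Z$ has upper box dimension at most $3/2$. We may assume that $\pi\mathcal Z$ lies in a compact cube of a coordinate chart. Decreasing $\tau$, we may also assume
\begin{equation}\label{smallV}
2^{k+1}\mu\{0<|V|<2\tau\}\leq\vartheta/100 .
\end{equation}

\smallskip\noindent\emph{Step 2. A test function.}
Let $H_j$ be the entropy, in base $2$, of $\vartheta^{-1}\pi_*(\mu|_{\mathcal Z})$ for the partition into dyadic cubes of side $2^{-j}$. Then $\limsup H_j/j\leq3/2$. So for each integer $P\geq1$ there are infinitely many $j$ with $H_{j+P}-H_j\leq\frac{49}{32}P$. Take such a $j$ and put $\rho=2^{-j-P}$. Call a cube of side $\rho$ \emph{heavy} if it has positive mass and carries at least a fraction $2^{-7P/4}$ of the mass of the cube of side $2^P\rho$ that contains it. By Markov's inequality, the heavy cubes have total mass at least $1/8$. Each cube of side $2^P\rho$ contains at most $2^{7P/4}$ of them.

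Choose a smooth $\psi:M\to[0,1]$, equal to $1$ on the heavy cubes and supported in their triples, with $\|\psi\|_{C^i}\leq C\rho^{-i}$ for $i\leq k$. Put $F(\l)=\mu(\psi\circ\Psi_\l)$.

\smallskip\noindent\emph{Step 3. For a suitable fixed $P$ and all small $\rho$ as above, there is $\l\in(0,2^P\rho]$ with $|\mathsf D_\l F|\geq\vartheta/20$.}
Put $I=[0,2^P\rho]$, and let $1\leq i\leq k+1$ and $|V(v)|\geq\tau$. By Lemma \ref{morse} ii), the differential of the map
\[
(t,\l)\in I^2\mapsto\Psi_{i\l}(\Phi_tv)
\]
is uniformly close to $(t,\l)\mapsto tv+i\l V(v)$ when $\rho$ is small. So this map is bi-Lipschitz, with a constant $C_\tau$ independent of $P$. Its image meets the triples of at most $C_\tau2^{7P/4}$ heavy cubes, and each triple has a preimage of area at most $C_\tau\rho^2$. Hence the average of $\psi(\Psi_{i\l}(\Phi_tv))$ over $I^2$ is at most $C_\tau2^{-P/4}$.

For small $\rho$, if $|V(\Phi_tv)|\geq2\tau$ for some $t\in I$, then $|V(v)|\geq\tau$. By the invariance of $\mu$, we deduce
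\[
\frac1{|I|}\int_I\int_{\{|V|\geq2\tau\}}\psi\circ\Psi_{i\l}\,d\mu\,d\l\leq C_\tau2^{-P/4}.
\]
Fix $P$ large. Then there is $\l\in I$, $\l>0$, for which the terms $i\geq1$ of $\mathsf D_\l F$ contribute at most $\vartheta/100$ on $\{|V|\geq2\tau\}$. The term $i=0$ contributes at least $\vartheta/8$ on that set. The set $\{0<|V|<2\tau\}$ contributes at most $\vartheta/100$ in all, by \eqref{smallV}. On $\{V=0\}$ we have $\Psi_{i\l}=\pi+o(\rho)$ uniformly. As $|\nabla\psi|\leq C/\rho$, the contribution of this set tends to $0$ with $\rho$. This proves the assertion.

\smallskip\noindent\emph{Step 4. The perturbation.}
Put $\varphi=\rho^k\psi$, so that $\|\varphi\|_{C^k}\leq C$. Let $0\leq s\leq\e$ and $0\leq\l\leq(k+1)2^P\rho$, and put $g=(1+s\varphi)g^\l$. Below, $o(1)$ tends to $0$ as $(\e,\rho)\to(0,0)$, uniformly in $s$, $\l$ and $\psi$. We have $\|g-g_0\|_{C^k}=o(1)$. By \eqref{diag},
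\[
\pp_s\ell(g)=D_1\Lambda(g,g)[\varphi g^\l]+D_2\Lambda(g,g)[\varphi g^\l].
\]
Since $D_1\Lambda$ is continuous with values in the dual of $L^\infty$, the first term is
\[
\rho^k\big(D_1\Lambda(g_0,g_0)[\psi g_0]+o(1)\big).
\]
By \eqref{first}, the second term is $\frac12\rho^k(\mu_g(\psi\circ\Psi_g)+o(1))$. Now $\|\psi\circ\Psi_g\|_{C^{\alpha/2}}\leq C\rho^{-1/2}$ and $\|g-g_0\|_{L^\infty}\leq C2^P\rho$. So, by \eqref{mu}, replacing $\mu_g$ by $\mu$ costs $O(\rho^{1/2})$. Next, Lemma \ref{morse} ii) gives
\[
|\Psi_g-\Psi_\l|\leq C\|g-g^\l\|_{C^1}\leq C\e\rho^{k-1}\leq C\e\rho .
\]
So replacing $\psi\circ\Psi_g$ by $\psi\circ\Psi_\l$ costs $O(\e)$. Integrating in $s$, we get, for $g'=(1+\e\varphi)g_0$,
\[
f_{g'}(\l)-f_{g_0}(\l)=\e\rho^k\big(D_1\Lambda(g_0,g_0)[\psi g_0]+\tfrac12F(\l)+o(1)\big).
\]
The first term in the bracket does not depend on $\l$. Fix $\e$ small enough that $g'\in\mathcal F_n$ and that the errors are negligible against $\vartheta$ for small $\rho$. With $\l$ as in Step 3,
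\[
|\mathsf D_\l f_{g'}-\mathsf D_\l f_{g_0}|\geq\e\rho^k\vartheta/50
\]
for arbitrarily small $\rho$. But $\l\leq2^P\rho$, so \eqref{absurd} shows that the left side is $o(\rho^k)$ as $\rho\to0$. This contradiction proves Theorem \ref{sharp}. \qed

\section{Analyticity of the harmonic measure and of the Martin kernel}

Fix $g_0\in\Mb(M)$. In this section $A_0$, $L$ and $G$ refer to $g_0$. We write $A=A_0+Z$, where $Z$ is a $\Gamma$-invariant complex symmetric field, small in $L^\infty$. It suffices to prove holomorphy in $Z$. The pairing $\langle\cdot,\cdot\rangle$ is extended bilinearly. For $1<p\leq\infty$, let $\mathcal B_p$ be the Banach space of complex vector fields $H$ such that $(\|H\|_{B_\g})_\g\in l^p(\Gamma)$.

\subsection{The harmonic measure}

\begin{proof}[Proof of Theorem \ref{analytic} {\rm i)}]
Choose $\xi_\g\in\pp\M$ with $(\g o|\xi_\g)\geq d(o,\g o)-C$. This is possible because every point is near a bi-infinite geodesic. For $f\in C^\beta(\pp\M)$, put $F=\sum f(\xi_\g)\chi_\g$. Then $F$ has boundary values $f$, and $|\nabla F|\leq C\|f\|_{C^\beta}e^{-\beta d(o,\cdot)}$. So $f\mapsto\nabla F$ is bounded into $\mathcal B_p$ for some large finite $p$.

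For $H\in\mathcal B_p$, let $SH=\sum w_\g$, where $w_\g\in W^{1,2}(\M)$ solves $Lw_\g=\Div(\chi_\g H)$. By Lemma \ref{green} ii) and iii), $\nabla S$ is bounded on $\mathcal B_p$, and $H\mapsto(\sup_{B_\g}|SH|)_\g$ is bounded into $l^p(\Gamma)$. In particular $SH$ tends to $0$ at infinity. For small $Z$, set
\[
H=-(1+Z\nabla S)^{-1}A\nabla F,\qquad w=F+SH .
\]
Then $\Div(A\nabla w)=0$, and $w$ has boundary values $f$. The functional $f\mapsto w(o)$ is holomorphic in $Z$, by the Neumann series. For real $Z$, it is the harmonic measure of $A$.
\end{proof}

\subsection{The Martin kernel}
Fix $\xi\in\pp\M$. Let $K=K_\xi^{g_0}$ and $X=\nabla\ln K$. By the Harnack inequality and \eqref{local}, $\|X\|_{\mathcal B_\infty}\leq C$. All constants below are independent of $\xi$. We first invert the linearized Riccati equation.

\begin{lem}\label{linear}
There is a linear operator $T_\xi$ which sends $(F,f)$ to a gradient $\nabla v$ such that
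\[
Lv+2\langle A_0X,\nabla v\rangle=\Div F+f,\qquad
\|\nabla v\|_{\mathcal B_\infty}\leq C\big(\|F\|_{\mathcal B_\infty}+\sup_\g[f]_{B_\g}\big).
\]
It sends real data to real fields.
\end{lem}

\begin{proof}
We may assume that the data are real, of norm $1$. Note that $L(Kv)=K(Lv+2\langle A_0X,\nabla v\rangle)$. Let $w_\g\in W^{1,2}(\M)$ solve
\[
Lw_\g=K\big(\Div(\chi_\g F)+\chi_\g f\big)=\Div(K\chi_\g F)+K\chi_\g\big(f-\langle X,F\rangle\big),
\]
and put $v_\g=w_\g/K$. We show that $\sum_\g\nabla v_\g$ converges on each ball $B=B_{\g'}$, with a uniform bound. Write $x=\g'o$, $y=\g o$ and $j=\lfloor(y|\xi)_x\rfloor$. We claim that
\begin{equation}\label{term}
\|\nabla v_\g\|_B\leq Ce^{-\e j}\,\Gb(x,y)\,K(y)/K(x).
\end{equation}
The data of the equation for $w_\g$ have norm at most $CK(y)$. For bounded $j$, \eqref{term} follows from Lemma \ref{green} iii). For large $j$, Lemma \ref{green} iii) allows us to apply Lemma \ref{osc} to $w_\g/(CK(y))$. It bounds the oscillation of $v_\g$ on $B(x,R+1)$ by the right side of \eqref{term}. The function $w_\g-v_\g(x)K$ is harmonic on that ball, so \eqref{local} gives \eqref{term}.

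Let $p_j$ be the point at distance $j$ from $x$ on the ray $[x,\xi)$. It is near $[x,y]$ and near $[y,\xi)$. By Lemma \ref{ancona} and \eqref{Kbound},
\[
\frac{\Gb(x,y)K(y)}{K(x)}\leq C\,\frac{\Gb(x,p_j)\Gb(p_j,y)\cdot\Gb(y,p_j)K(p_j)}{\Gb(x,p_j)K(p_j)}=C\,\Gb(p_j,y)^2 .
\]
Therefore, by Lemma \ref{green} ii),
\[
\sum_\g\|\nabla v_\g\|_B\leq C\sum_{j\geq0}e^{-\e j}\sum_\g\Gb(p_j,\g o)^2\leq C .
\]
The sum $\sum\nabla v_\g$ is a gradient and satisfies the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic} {\rm ii)}]
We look for the Martin kernel of $A$ in the form $Ke^v$, with $v(o)=0$. Put $Y=\nabla v$. The equation $\Div(A\nabla(Ke^v))=0$ is
\[
\Div\big(A(X+Y)\big)+\langle A(X+Y),X+Y\rangle=0 .
\]
It holds for $Z=0$, $Y=0$. Subtracting that case, we see that it is enough to solve
\[
Y=-T_\xi\Big(Z(X+Y),\ \langle A_0Y,Y\rangle+\langle Z(X+Y),X+Y\rangle\Big)
\]
in $\mathcal B_\infty$. Since $[\langle F,F'\rangle]_B\leq\|F\|_B\|F'\|_B$, the right side is a continuous polynomial in $(Z,Y)$. For small $Z$, it is a contraction of a fixed small ball of $\mathcal B_\infty$. The fixed point is a gradient, holomorphic in $Z$ on a ball independent of $\xi$, and
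\begin{equation}\label{growth}
\|\nabla v\|_{\mathcal B_\infty}\leq C\|Z\|,\qquad|v(x)|\leq C\|Z\|\,(1+d(o,x)).
\end{equation}

Let $Z$ be real. Then $Ke^v$ is positive and harmonic for $A$, so it is $\int K^A_\eta\,d\nu'(\eta)$ for a probability measure $\nu'$. Away from $\xi$, $K$ decays exponentially, by \eqref{Kbound} and Lemma \ref{green} i). By \eqref{growth}, for small $Z$, $Ke^v$ tends to $0$ at every boundary point other than $\xi$. If $D\subset\pp\M\setminus\{\xi\}$ is compact, then $\int_DK^A_\eta\,d\nu'$ tends to $0$ at those points and, by \eqref{Kbound}, also at $\xi$. By the maximum principle, $\nu'(D)=0$. Hence $Ke^v=K^A_\xi$.

Thus $\ln K^A_\xi|_B$ has a holomorphic extension with values in $W^{1,2}(B)\cap C(\overline B)$, bounded uniformly in $\xi$. For real $Z$ it is uniformly H\"older in $\xi$, by \eqref{strong} and \eqref{local}. Lemma \ref{two} concludes.
\end{proof}

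\subsection{The harmonic current}

\begin{proof}[Proof of Theorem \ref{analytic} {\rm iii)}]
By a partition of unity we may assume $D=D_1\times D_2$, with $D_1,D_2$ disjoint and compact. Fix a bounded Lipschitz function $F$, equal to $1$ near $D_1$ and to $0$ near $D_2$ in $\M\cup\pp\M$. For complex $Z$ and $(\xi,\eta)\in D$, define $\Theta(\xi,\eta)$ by \eqref{flux}, using the holomorphic extensions of the Martin kernels. On the support of $\nabla F$, both $(x|\xi)$ and $(x|\eta)$ are bounded. By \eqref{Kbound}, \eqref{growth} and Lemma \ref{green} i), the contribution of $B_\g$ is at most
\[
C\,\Gb(o,\g o)^2e^{C\|Z\|d(o,\g o)}\leq C\,\Gb(o,\g o)^{3/2}
\]
for small $Z$. This is summable, so $\Theta$ is bounded and holomorphic in $Z$. For real $Z$ it is uniformly H\"older on $D$, by \eqref{strong}. By Lemma \ref{two}, it is holomorphic with values in a H\"older space on $D$.

A $C^\beta$ function on $\pp\M\times\pp\M$ is a $C^{\beta/2}$ function with values in $C^{\beta/2}(\pp\M)$. So, by i), $\nu\otimes\nu$ is analytic in the dual of every H\"older space. Since $\Vol_g(M)$ is analytic, the claim follows.
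\end{proof}

\section{Regularity of the entropy}

\begin{proof}[Proof of Theorem \ref{entropy}]
For $g\in\Mb(M)$, put
\[
\overline h(g)=\frac1{\Vol_g(M)}\int_{\pp\M}Q^g(\xi)\,d\nu^g(\xi),\qquad
Q^g(\xi)=\int\chi\,\langle A\nabla\ln K^g_\xi,\nabla\ln K^g_\xi\rangle\,K^g_\xi\,dx .
\]
By \eqref{kaim}, $\overline h=h$ on $\mathcal M^2(M)$. Let $g_0\in\Mb(M)$, and apply Theorem \ref{analytic} ii) with $B=B(o,R)$. It shows that $g\mapsto Q^g$ is real analytic near $g_0$ with values in $C^\beta(\pp\M)$, for some $\beta>0$. By Theorem \ref{analytic} i), $g\mapsto\nu^g$ is real analytic with values in the dual of that space. Hence $\overline h$ is real analytic near $g_0$.
\end{proof}

\end{document}
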